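\documentclass[aps, pra, reprint, onecolumn, notitlepage, tightenlines, 11pt]{revtex4-2}

\usepackage{amsmath, amssymb, amsthm, mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\MAP}{MAP}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Polynomial-Time Algorithms for Zero-Free Permanents and Polymer Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

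\begin{abstract}
    We show that Barvinok's interpolation method runs in randomised polynomial time, rather than quasi-polynomial time, for every polynomial that has no zeros in a polydisc of fixed radius greater than one and is the multi-affine part of an efficiently computable power series. No sparsity, positivity, or absolute convergence is required. This gives fully polynomial randomised approximation schemes for permanents, hafnians, mixed discriminants, and sums of powers of principal minors of dense complex matrices in their zero-free polydiscs. We also show that randomness is necessary in the oracle model, and that zero-freeness in a single variable does not suffice unless a \#W[1]-hard problem is tractable. The algorithm combines a polymer model representation, colour coding, and the tree formula for Gaussian cumulants.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:Introduction}

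Exact evaluation of the permanent is \#P-hard~\cite{valiant}. When the entries are non-negative, it can be approximated in randomised polynomial time~\cite{jsv}, whereas for complex entries multiplicative approximation remains \#P-hard~\cite{aa}. The main source of positive results for complex entries is the interpolation method of Barvinok~\cite{barvinokbook}. If a polynomial of degree $n$ has no zeros in a fixed region containing $0$ and $1$, then its value at $1$ is determined to relative error $\epsilon$ by $O(\log(n/\epsilon))$ Taylor coefficients of its logarithm. Finding these coefficients by enumeration takes time $n^{O(\log(n/\epsilon))}$. This is the runtime that Barvinok obtained for permanents and hafnians with entries near one~\cite{barvinok2017}, permanents of diagonally-dominant matrices~\cite{barvinok2019}, mixed discriminants of matrices near the identity, and sums of powers of principal minors of strict contractions~\cite{barvinok2020}.

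A central question about the method is when its runtime can be made polynomial. Patel and Regts achieved this on bounded-degree graphs~\cite{patelregts}, and the cluster expansion of a polymer model~\cite{gruberkunz, koteckypreiss} gives similar results~\cite{hpr}. Three recent works go beyond bounded degree. Yin and Zhang gave deterministic algorithms for several spin systems on arbitrary graphs by compressing an absolutely convergent high-temperature expansion and extrapolating~\cite{yinzhang}. Yi gave deterministic algorithms for dense instances with uniformly small entries and a spectral gap by a Gaussian resummation~\cite{yi}. Closest to our work, Mann gave a randomised quadratic-time algorithm for permanents of diagonally-dominant matrices by sampling terms of the cluster expansion according to their absolute values, and asked which other polymer models can be treated in this way~\cite{mann}.

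Sampling by absolute value requires absolute convergence, which is much stronger than zero-freeness. For example, let $B$ be a Hadamard matrix scaled to have small constant operator norm. Then $\per(I+zB)$ has no zeros in the unit disc, but the cycles of length three through any element have total absolute weight of order $\sqrt{n}$. For large $n$, the cluster expansion in the cycle weights is therefore not absolutely convergent. Zero-freeness is here a result of cancellation, and an efficient algorithm has to preserve that cancellation.

In this paper, we show that zero-freeness is itself enough. Let $Z$ be a multi-affine polynomial in $n$ variables with no zeros in the polydisc of radius $\lambda$, for any fixed $\lambda>1$. Suppose that $Z$ is the multi-affine part of a power series whose homogeneous components can be evaluated efficiently. We prove that there is a fully polynomial randomised approximation scheme for $Z(1,\dots,1)$ (Theorem~\ref{theorem:Main}). The power series is otherwise arbitrary, and need not be bounded, zero-free, or convergent. More generally, it suffices that $Z$ has no zeros in a small polydisc and in a region of the diagonal. The theorem and its proof make all of the algorithms of Barvinok listed above run in randomised polynomial time. In particular, we approximate the permanent of every matrix whose permanent stays non-zero when the off-diagonal part of each row is multiplied by any complex number of modulus less than $\lambda$. We also obtain an analogue of the Patel--Regts theorem for $\per(I+B)$ in which bounded degree is replaced by bounded operator norm. To our knowledge, no polynomial-time algorithm was known for these two classes, or for the sums of powers of principal minors.

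The proof has three steps. First, we write $Z$ as the partition function of a polymer model, and show that zero-freeness implies a condition of Gruber--Kunz type with the absolute value \emph{outside} the sum over polymers. Up to a constant factor in the radius, this condition turns out to be equivalent to zero-freeness. Second, we express the exclusion between polymers as a Gaussian average, and expand the logarithm using the forest formula of Brydges and Kennedy~\cite{brydgeskennedy} and Abdesselam and Rivasseau~\cite{abdesselamrivasseau}. This step follows the idea of Rivasseau's loop vertex expansion~\cite{rivasseau}. Each term is a tensor network on a tree. Third, we sample the tree, but contract the network exactly, so that the cancellations are retained. The tensors are not efficiently computable, and we replace them by unbiased estimates obtained from colour coding~\cite{ayz, pratt}.

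We complement the algorithm with two lower bounds. A deterministic algorithm with the same oracle requires $n^{\Omega(\log n)}$ calls at inverse polynomial error, so Barvinok's runtime is optimal without randomness. Further, a polynomial-time algorithm for the permanent under zero-freeness in one variable alone would count $k$-matchings in time $2^{O(k)}\poly(n)$.

Section~\ref{section:Preliminaries} fixes notation and recalls the tree formula. Section~\ref{section:PolymerModelRepresentation} bounds the polymer weights and constructs the Gaussian representation. Section~\ref{section:ApproximationAlgorithms} contains the algorithm and its applications, and Section~\ref{section:LowerBounds} contains the lower bounds. Section~\ref{section:ConclusionOutlook} discusses what remains open.

\section{Preliminaries}
\label{section:Preliminaries}

\subsection{Multi-Affine Polynomials}

Let $\D_\rho\coloneqq\{z\in\C\mid\abs{z}<\rho\}$, let $\one\coloneqq(1,\dots,1)$, and write $x^S\coloneqq\prod_{j\in S}x_j$ for $S\subseteq[n]$. A polynomial is \emph{multi-affine} if it is a linear combination of the monomials $x^S$. For a formal power series $f$ in $x_1,\dots,x_n$, we write $f_t$ for its homogeneous component of degree $t$. Its \emph{multi-affine part} $\MAP(f)$ is obtained by deleting every monomial divisible by some $x_j^2$. Throughout, $Z$ denotes a multi-affine polynomial in $n$ variables with complex coefficients and $Z(0)=1$.

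\begin{definition}[Lift]
    A \emph{lift} of $Z$ is a formal power series $f$ with $\MAP(f)=Z$. An \emph{oracle} for the lift takes an integer $t\geq0$ and a point $x\in\C^n$, and returns $f_t(x)$.
\end{definition}

A lift can be much easier to evaluate than $Z$. In all of our applications, the oracle can be implemented in time $\poly(n,t)$.

\subsection{Polymer Models}

Our \emph{polymers} are the non-empty subsets of $[n]$, and two polymers are \emph{compatible} when they are disjoint~\cite{gruberkunz}. Define the \emph{polymer weights} $w_\gamma$ of $Z$ by
\begin{equation}
    U(x) \coloneqq \MAP(\log Z)(x) = \sum_{\gamma}w_\gamma x^\gamma. \notag
\end{equation}
Taking the multi-affine part is reduction modulo the ideal $(x_1^2,\dots,x_n^2)$. Hence $U=\MAP(\log f)$ for every lift $f$, and
\begin{equation}
    Z(x) = \MAP(e^U)(x) = \sum_{\Gamma}\prod_{\gamma\in\Gamma}w_\gamma x^\gamma, \notag
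\end{equation}
where $\Gamma$ ranges over the sets of pairwise compatible polymers. Thus every $Z$ is the partition function of a polymer model. The usual criteria for convergence of the cluster expansion bound sums of $\abs{w_\gamma}$. We use the following weaker condition.

\begin{definition}[Bounded polynomial]
    Let $K>0$. The polynomial $Z$ is \emph{$K$-bounded} if, for all $j\in[n]$, all $t\geq1$, and all $x\in\C^n$ with $\norm{x}_\infty\leq1$,
    \begin{equation}
        \abs{\partial_jU_t(x)} = \Bigg\lvert\sum_{\gamma\ni j,\ \abs{\gamma}=t}w_\gamma x^{\gamma\setminus\{j\}}\Bigg\rvert \leq K^t. \notag
    \end{equation}
\end{definition}

\subsection{Tree Formula}

We identify a forest $T$ on $[m]$ with its set of edges. For $\theta\in[0,1]^T$, let $\Sigma^{T,\theta}$ be the $m\times m$ matrix with unit diagonal whose $(a,b)$ entry is the minimum of $\theta$ on the path from $a$ to $b$, or zero if there is no such path. This matrix is positive semidefinite, since it is an average of indicator matrices of equivalence relations. The \emph{forest formula}~\cite{brydgeskennedy, abdesselamrivasseau} states that every polynomial $\Psi$ in the variables $(\Sigma_{ab})_{a<b}$ satisfies
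\begin{equation}
    \Psi(\one) = \sum_{T\text{ forest}}\int_{[0,1]^T}\Bigg(\prod_{ab\in T}\frac{\partial}{\partial\Sigma_{ab}}\Bigg)\Psi\big(\Sigma^{T,\theta}\big)\,d\theta. \notag
\end{equation}

Let $\E_{T,\theta}$ denote expectation over jointly Gaussian centred vectors $g^1,\dots,g^m\in\R^N$ with $\E[g^a_ig^b_j]=\delta_{ij}\Sigma^{T,\theta}_{ab}$, and let $\Delta_{ab}\coloneqq\sum_i\partial^2/\partial g^a_i\partial g^b_i$. We need the following standard consequence for joint cumulants, which we denote by $\kappa$.

\begin{lemma}
    \label{lemma:TreeFormula}
    Let $G_1,\dots,G_m:\R^N\to\C$ be bounded smooth functions with bounded derivatives of every order, and let $g$ be a standard Gaussian vector. Then
    \begin{equation}
        \kappa\big(G_1(g),\dots,G_m(g)\big) = \sum_{T\text{ tree on }[m]}\int_{[0,1]^T}\E_{T,\theta}\Bigg[\Bigg(\prod_{ab\in T}\Delta_{ab}\Bigg)\prod_{a\in[m]}G_a(g^a)\Bigg]d\theta. \notag
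    \end{equation}
\end{lemma}

\begin{proof}
    We first prove the identity for polynomials $G_a$. By Wick's rule, the expectation of $\prod_aG_a(g^a)$ is a polynomial $\Psi$ in the off-diagonal covariances, and differentiating in $\Sigma_{ab}$ inserts $\Delta_{ab}$. The forest formula writes $\Psi(\one)=\E[\prod_aG_a(g)]$ as a sum over forests, and each term factorises over the components. The moment is therefore a sum, over the partitions of $[m]$, of products of tree sums. This relation characterises the cumulants. By H\"older's inequality, both sides of the identity are continuous in each $G_a$ in the Gaussian Sobolev norm with $m$ derivatives in $L^m$. The general case follows, since polynomials are dense in this norm.
\end{proof}

\subsection{Approximation Schemes}

We say that $\hat{z}$ approximates $z\in\C$ to \emph{relative error} $\epsilon$ if $\abs{\hat{z}-z}\leq\epsilon\abs{z}$. A \emph{fully polynomial randomised approximation scheme} achieves any requested relative error $\epsilon\in(0,1]$ with probability at least $\frac{2}{3}$ in time $\poly(n,\epsilon^{-1})$. As in Ref.~\cite{mann}, we charge unit cost for arithmetic, elementary functions, and uniform random numbers. We also charge unit cost for an oracle call. For a matrix, $\norm{\cdot}$ is the operator norm.

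\section{Polymer Model Representation}
\label{section:PolymerModelRepresentation}

In this section we show that zero-free polynomials are bounded, and that bounded polynomials can be written as Gaussian averages with controlled derivatives.

For $h\in\C^2$, let $u(h)\coloneqq\exp(-(h_1^2+h_2^2)/2)$. If $h$ is a real standard Gaussian vector, then $u(h)$ is uniform on $[0,1]$. If $h=a+ib$ with $a,b\in\R^2$ and $\norm{b}_2\leq1$, then
\begin{equation}
    \label{equation:Lipschitz}
    \norm{\nabla u(h)}_2 \leq \big(1+\norm{a}_2^2\big)^{1/2}e^{(1-\norm{a}_2^2)/2} \leq e^{1/2}.
\end{equation}
Our first lemma uses $u$ to express the multi-affine part as an average over bounded random variables.

\begin{lemma}
    \label{lemma:Averaging}
    For every $k\geq1$, there is an elementary entire function $\sigma:\C^{2k}\to\C$ with the following properties.
    \begin{enumerate}
        \item If $h\in\R^{2k}$ and $y\in\C^{2k}$ with $\norm{y}_2\leq\frac{1}{16}$, then $\abs{\sigma(h)}\leq4$ and $\abs{\sigma(h+y)}\leq8$.
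        \item If $g_1,\dots,g_n\in\R^{2k}$ are independent standard Gaussian vectors and $P$ is a polynomial of degree at most $k$, then $\MAP(P)(x)=\E[P(x_1\sigma(g_1),\dots,x_n\sigma(g_n))]$.
    \end{enumerate}
    In particular, every homogeneous polynomial $P$ of degree $t$ satisfies
    \begin{equation}
        \label{equation:MAPBound}
        \sup_{\norm{x}_\infty\leq1}\abs{\MAP(P)(x)} \leq 4^t\sup_{\norm{x}_\infty\leq1}\abs{P(x)}.
    \end{equation}
\end{lemma}

\begin{proof}
    Write $h=(h^{(2)},\dots,h^{(k+1)})$ with $h^{(p)}\in\C^2$, and define
    \begin{equation}
        \sigma(h) \coloneqq \prod_{p=2}^{k+1}\frac{\pi/p}{\sin(\pi/p)}\exp\left(\frac{\pi i}{p}\big(2u(h^{(p)})-1\big)\right). \notag
    \end{equation}
    Since $\log(s/\sin s)\leq s^2/5$ for $0<s\leq\frac{\pi}{2}$, we have $\abs{\sigma(h)}\leq\exp\big(\frac{\pi^2}{5}(\frac{\pi^2}{6}-1)\big)<4$ for real $h$. By Eq.~\eqref{equation:Lipschitz} and the Cauchy--Schwarz inequality, replacing $h$ by $h+y$ changes the total exponent by at most $2\pi e^{1/2}\norm{y}_2<\log2$. This gives the first property.

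    For a standard Gaussian $h$ and $r\geq1$, the $r$th power of the $p$th exponential has mean $\sin(\pi r/p)/(\pi r/p)$, which vanishes when $p=r$. By independence, $\E[\sigma(h)]=1$ and $\E[\sigma(h)^r]=0$ for $2\leq r\leq k$. The second property follows for each monomial, and Eq.~\eqref{equation:MAPBound} follows by homogeneity.
\end{proof}

The next lemma converts zero-freeness into a bound on the polymer weights.

\begin{lemma}
    \label{lemma:Bounded}
    If $Z$ has no zeros in $\D_\rho^n$, then $Z$ is $(4/\rho)$-bounded.
\end{lemma}

\begin{proof}
    Fix $j\in[n]$ and write $Z=a+bx_j$, where the polynomials $a$ and $b$ do not depend on $x_j$. When the other variables lie in $\D_\rho$, the function $x_j\mapsto a+bx_j$ has no zero in $\D_\rho$, and so $a\neq0$ and $\abs{b/a}\leq1/\rho$. By Cauchy's estimate, $\abs{(b/a)_{t-1}(x)}\leq\rho^{-t}$ whenever $\norm{x}_\infty\leq1$. The coefficient of $x_j$ in $\log Z$ is $b/a$. Hence $\partial_jU_t=\MAP((b/a)_{t-1})$, and Eq.~\eqref{equation:MAPBound} gives the claim.
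\end{proof}

We now specify the input of our estimator. For $y\in\C^{n\times d}$ with rows $y_1,\dots,y_n$, let $\norm{y}_*\coloneqq\max_j\norm{y_j}_2$.

\begin{definition}[Gaussian representation]
    Let $p$ be a univariate polynomial with $p(0)=1$. A \emph{Gaussian representation} of $p$ with $n$ sites, order $k$, and rate $L$ consists of random entire functions $F_1,\dots,F_k$ on $\C^{n\times d}$, where $d\leq\poly(n,k)$, such that the following hold. Each $F_t$ is drawn from a finite set of functions, and $\bar{F}_t$ denotes its mean.
    \begin{enumerate}
        \item[(G1)] For a standard Gaussian $g\in\R^{n\times d}$, as formal power series,
        \begin{equation}
            p(z) \equiv \E_g\left[\exp\left(\sum_{t=1}^kz^t\bar{F}_t(g)\right)\right] \pmod{z^{k+1}}. \notag
        \end{equation}
        \item[(G2)] Every realisation of $F_t$ satisfies $\abs{F_t(g)}\leq nL^t$ and $\norm{\nabla F_t(g+y)}_*\leq L^t$ for all real $g$ and all complex $y$ with $\norm{y}_*\leq\frac{1}{32}$.
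        \item[(G3)] In time $2^k\poly(n,k)$, one can sample a description of $F_t$, and compute from it the coefficient $[\tau^\ell]F_t(g+\tau y)$ for any given $g$, $y$, and $\ell\leq k$.
    \end{enumerate}
\end{definition}

The final lemma of this section constructs such a representation from an arbitrary lift.

\begin{lemma}
    \label{lemma:Representation}
    Let $Z$ be $K$-bounded. Given an oracle for a lift of $Z$, the polynomial $p(z)=Z(z\one)$ has a Gaussian representation of every order $k$, with $n$ sites and rate $512eK$.
\end{lemma}

\begin{proof}
    For a colouring $\chi:[n]\to[t]$, define
    \begin{equation}
        U_{t,\chi}(x) \coloneqq \frac{t^t}{t!}\sum_{\abs{\gamma}=t,\ \chi(\gamma)=[t]}w_\gamma x^\gamma. \notag
    \end{equation}
    If $\chi$ is uniformly random, then $U_{t,\chi}$ has mean $U_t$. Take $d=2k$, let $\sigma$ be as in Lemma~\ref{lemma:Averaging}, and set
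    \begin{equation}
        F_t(g) \coloneqq U_{t,\chi}\big(\sigma(g_1),\dots,\sigma(g_n)\big). \notag
    \end{equation}
    For $\ell\leq k$, the coefficient of $z^\ell$ in $\exp(\sum_tz^tU_t(x))$ is a homogeneous polynomial of degree $\ell$ with multi-affine part $Z_\ell$. Lemma~\ref{lemma:Averaging} therefore gives (G1).

    For $C\subseteq[t]$, let $x|_C$ be obtained from $x$ by setting $x_j=0$ whenever $\chi(j)\notin C$. Let $P$ be any homogeneous polynomial of degree $t$ with $\MAP(P)=U_t$. Then
    \begin{equation}
        \label{equation:InclusionExclusion}
        U_{t,\chi}(x) = \frac{t^t}{t!}\sum_{C\subseteq[t]}(-1)^{t-\abs{C}}P(x|_C).
    \end{equation}
    Indeed, the sum retains exactly the monomials that use all $t$ colours, and these are multi-affine because they have degree $t$. We apply this identity with one choice of $P$ for the bounds and another for the computation.

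    Taking $P=U_t$ and using $t^t/t!\leq e^t$ gives $\abs{\partial_jU_{t,\chi}(x)}\leq(2eK)^t\norm{x}_\infty^{t-1}$. By Euler's identity for homogeneous polynomials, $\abs{F_t(g)}\leq n(8eK)^t$ for real $g$. If $\norm{y}_*\leq\frac{1}{32}$, then Lemma~\ref{lemma:Averaging} and Cauchy's estimate give $\abs{\sigma(g_j+y_j)}\leq8$ and $\norm{\nabla\sigma(g_j+y_j)}_2\leq256$. By the chain rule,
    \begin{equation}
        \norm{\nabla F_t(g+y)}_* \leq 256\cdot8^{t-1}(2eK)^t \leq (512eK)^t. \notag
    \end{equation}
    This proves (G2).

    Now take $P=(\log f)_t$, where $f$ is the given lift. Since $P(x)=[z^t]\log(\sum_{s\leq t}f_s(x)z^s)$, it can be evaluated with $t$ oracle calls and $\poly(t)$ further operations. By Eq.~\eqref{equation:InclusionExclusion}, $U_{t,\chi}$ can be evaluated in time $2^t\poly(n,t)$. To compute $[\tau^\ell]F_t(g+\tau y)$, replace each $\sigma(g_j+\tau y_j)$ by its Taylor polynomial of degree $\ell$ in $\tau$, which is found by power series arithmetic. The result is a polynomial in $\tau$ of degree at most $t\ell$ with the same coefficient of $\tau^\ell$, and we recover it by interpolation. This proves (G3).
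\end{proof}

\section{Approximation Algorithms}
\label{section:ApproximationAlgorithms}

In this section we estimate the Taylor coefficients of the logarithm from a Gaussian representation, deduce the approximation scheme, and apply it to permanents and related quantities.

\subsection{Tree Estimator}

Write $\log p(z)=\sum_{k\geq1}c_kz^k$. For a tree $T$ on $[m]$ with $m\geq2$ and degrees $d_1,\dots,d_m$, let
\begin{equation}
    q(T) \coloneqq \binom{2m-3}{m-1}^{-1}\frac{\prod_{a\in[m]}(d_a-1)!}{(m-2)!}. \notag
\end{equation}
There are $\binom{2m-3}{m-1}$ degree sequences, and $(m-2)!/\prod_a(d_a-1)!$ trees with each. Hence $q$ is a probability distribution. It can be sampled by choosing a uniformly random degree sequence and then a uniformly random Pr\"ufer code with those degrees. For $m=1$, we set $q(T)=1$ for the unique tree.

\begin{definition}[Tree estimator]
    Given a Gaussian representation of order $k$, the \emph{tree estimator} proceeds as follows.
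    \begin{enumerate}
        \item Choose $(t_1,\dots,t_m)$ uniformly from the $2^{k-1}$ compositions of $k$ into positive parts.
        \item Choose a tree $T$ on $[m]$ according to $q$, and choose $\theta\in[0,1]^T$ uniformly.
        \item Sample $g^1,\dots,g^m\in\R^{n\times d}$ from the Gaussian distribution of $\E_{T,\theta}$.
        \item Independently for each $a\in[m]$, sample a copy $F^a$ of $F_{t_a}$.
        \item Return
        \begin{equation}
            X \coloneqq \frac{2^{k-1}}{m!\,q(T)}\,\Phi, \quad\text{where}\quad \Phi \coloneqq \Bigg(\prod_{ab\in T}\Delta_{ab}\Bigg)\prod_{a\in[m]}F^a(g^a). \notag
        \end{equation}
    \end{enumerate}
\end{definition}

Although $\Phi$ is a sum of $(nd)^{m-1}$ terms, the next lemma shows that its size is only linear in $n$ and that it can be evaluated efficiently.

\begin{lemma}
    \label{lemma:TreeEstimator}
    For a Gaussian representation of $p$ with $n$ sites, order $k$, and rate $L$, the tree estimator runs in time $4^k\poly(n,k)$, and its output satisfies
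    \begin{equation}
        \E[X]=c_k \quad\text{and}\quad \abs{X}\leq n(256eL)^k. \notag
    \end{equation}
\end{lemma}

\begin{proof}
    We begin with a derivative bound. Let $D^rF(g)[y^1,\dots,y^r]$ denote the mixed derivative of $F$ at $g$ in the constant directions $y^1,\dots,y^r$. For $r\geq1$ and directions with $\norm{y^i}_*=1$, apply Cauchy's estimate to $\nabla F_t(g+\sum_i\tau_iy^i)$ on the polydisc $\abs{\tau_i}\leq1/(32r)$. By (G2), multilinearity, and $r^r\leq e^rr!$, we obtain for all real $g$ and all directions
    \begin{equation}
        \label{equation:DerivativeBound}
        \norm{\nabla D^rF_t(g)[y^1,\dots,y^r]}_* \leq r!\,(32e)^rL^t\prod_{i=1}^r\norm{y^i}_*.
    \end{equation}
    This also holds for $r=0$. In particular, each $\bar{F}_t$ satisfies the hypothesis of Lemma~\ref{lemma:TreeFormula}.

    We next compute the mean. By (G1) and the expansion of the logarithm in cumulants,
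    \begin{equation}
        c_k = \sum_{m=1}^k\frac{1}{m!}\sum_{t_1+\dots+t_m=k}\kappa\big(\bar{F}_{t_1}(g),\dots,\bar{F}_{t_m}(g)\big). \notag
    \end{equation}
    The quantity $\Phi$ is linear in each of the independent functions $F^a$, so averaging over step 4 replaces $F^a$ by $\bar{F}_{t_a}$. Averaging over the other steps and applying Lemma~\ref{lemma:TreeFormula} gives $\E[X]=c_k$.

    We now bound the output. If $m=1$, then $\abs{X}\leq2^{k-1}nL^k$ by (G2). Otherwise, root $T$ at a leaf $a_0$ with neighbour $a_1$. For each vertex $a\neq a_0$, with children $b_1,\dots,b_r$ and $r=d_a-1$, define recursively
    \begin{equation}
        y^a \coloneqq \nabla D^rF^a(g^a)[y^{b_1},\dots,y^{b_r}] \in \C^{n\times d}. \notag
    \end{equation}
    Summing over the index of each edge from the leaves towards the root shows that $\Phi$ is the bilinear inner product of $\nabla F^{a_0}(g^{a_0})$ and $y^{a_1}$. Hence $\abs{\Phi}\leq n\norm{\nabla F^{a_0}(g^{a_0})}_*\norm{y^{a_1}}_*$. By Eq.~\eqref{equation:DerivativeBound} and $\sum_a(d_a-1)=m-2$,
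    \begin{equation}
        \abs{\Phi} \leq nL^k(32e)^{m-2}\prod_{a\in[m]}(d_a-1)!. \notag
    \end{equation}
    The factorials cancel against those in $q(T)$. Since $m\leq k$,
    \begin{equation}
        \abs{X} \leq 2^{k-1}\binom{2m-3}{m-1}(32e)^{m-2}nL^k \leq n(256eL)^k. \notag
    \end{equation}

    It remains to bound the runtime. The sampling steps are efficient, and we evaluate $\Phi$ by the recursion above. Each of the $nd$ entries of $y^a$, or of $\nabla F^{a_0}(g^{a_0})$, is a mixed derivative of some order $\ell\leq k$. By polarisation,
    \begin{equation}
        D^\ell F(g)[y^1,\dots,y^\ell] = \sum_{C\subseteq[\ell]}(-1)^{\ell-\abs{C}}\,[\tau^\ell]F\Big(g+\tau\sum_{i\in C}y^i\Big). \notag
    \end{equation}
    There are at most $2^k$ terms, and each takes time $2^k\poly(n,k)$ by (G3).
\end{proof}

\subsection{Partition Function Estimator}

From now on, $\Omega\subseteq\C$ denotes a fixed connected open set containing $0$ and $1$. The next lemma inserts the tree estimator into Barvinok's interpolation argument~\cite{barvinokbook}.

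\begin{lemma}
    \label{lemma:Interpolation}
    Fix $\Omega$ and $L$. Let $p$ be a polynomial of degree $O(n)$ with $p(0)=1$ and no zeros in $\Omega$. Given Gaussian representations of $p$ of every order with $n$ sites and rate $L$, there is a fully polynomial randomised approximation scheme for $p(1)$.
\end{lemma}

\begin{proof}
    There are a constant $\beta>1$ and a polynomial $\phi$, depending only on $\Omega$, with $\phi(0)=0$, $\phi(1)=1$, and $\phi(\D_\beta)\subseteq\Omega$. To see this, apply the Riemann mapping theorem to a bounded simply connected subdomain containing $0$ and $1$, which gives a holomorphic map with these properties. Then decrease $\beta$ slightly, truncate the Taylor series, and normalise the value at $1$.

    The polynomial $p\circ\phi$ has degree $N=O(n)$ and no zeros in $\D_\beta$. Factorising it shows that the coefficient of $z^\ell$ in its logarithm has modulus at most $N\beta^{-\ell}$. Choose $M=O(\log(2n/\epsilon))$ with $M\geq1$ and $N\beta^{-M}/(\beta-1)\leq\epsilon/4$. Then a logarithm of $p(1)$ lies within $\epsilon/4$ of
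    \begin{equation}
        \sum_{k=1}^M\alpha_kc_k, \quad\text{where}\quad \alpha_k \coloneqq \sum_{\ell=1}^M[z^\ell]\phi(z)^k. \notag
    \end{equation}
    Let $\Lambda\geq1$ be a constant that is at least $256eL$ and at least the sum of the moduli of the coefficients of $\phi$. Then $\abs{\alpha_k}\leq\Lambda^M$. Set $\eta\coloneqq\epsilon/(4M\Lambda^M)$, and let $\hat{c}_k$ be the average of $\lceil3Mn^2\Lambda^{2M}\eta^{-2}\rceil$ independent runs of the tree estimator of order $k$. By Lemma~\ref{lemma:TreeEstimator}, Chebyshev's inequality, and a union bound, $\abs{\hat{c}_k-c_k}\leq\eta$ for all $k\leq M$ with probability at least $\frac{2}{3}$. In that event, $\exp(\sum_k\alpha_k\hat{c}_k)$ approximates $p(1)$ to relative error $e^{\epsilon/2}-1\leq\epsilon$. The total runtime is $2^{O(M)}\poly(n,\epsilon^{-1})=\poly(n,\epsilon^{-1})$.
\end{proof}

We can now prove the main result.

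\begin{theorem}
    \label{theorem:Main}
    Fix $\Omega$ and $\rho>0$. Let $Z$ be a multi-affine polynomial in $n$ variables with $Z(0)=1$, such that $Z$ has no zeros in $\D_\rho^n$ and $Z(z\one)\neq0$ for all $z\in\Omega$. Given an oracle for any lift of $Z$, there is a fully polynomial randomised approximation scheme for $Z(\one)$. In particular, this holds whenever $Z$ has no zeros in $\D_\lambda^n$ for a fixed $\lambda>1$.
\end{theorem}

\begin{proof}
    By Lemma~\ref{lemma:Bounded}, $Z$ is $(4/\rho)$-bounded. By Lemma~\ref{lemma:Representation}, $Z(z\one)$ has Gaussian representations of every order with a rate depending only on $\rho$. Its degree is at most $n$, so Lemma~\ref{lemma:Interpolation} applies. For the last statement, take $\rho=\lambda$ and $\Omega=\D_\lambda$.
\end{proof}

The tree estimator also gives a converse to Lemma~\ref{lemma:Bounded}, so that boundedness characterises zero-freeness up to a constant factor in the radius.

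\begin{corollary}
    \label{corollary:Converse}
    If $Z$ is $K$-bounded, then $Z$ has no zeros in $\D_\rho^n$ for $\rho=2^{-20}/K$.
\end{corollary}

\begin{proof}
    Let $\norm{x}_\infty\leq1$. Multiplying the $j$th variable by $x_j$ for each $j$ preserves $K$-boundedness, and every multi-affine polynomial is a lift of itself. By Lemmas~\ref{lemma:Representation} and~\ref{lemma:TreeEstimator}, the coefficient of $z^k$ in $\log Z(zx)$ has modulus at most $n(2^{17}e^2K)^k\leq n\rho^{-k}$. The series therefore converges on $\D_\rho$, where its exponential is $Z(zx)$.
\end{proof}

\subsection{Permanents and Related Quantities}

For $A\in\C^{n\times n}$ and $x\in\C^n$, let $A_x$ be obtained from $A$ by multiplying the off-diagonal entries of row $j$ by $x_j$, for each $j\in[n]$. We write $B[S]$ for the principal submatrix of $B$ indexed by $S$.

\begin{theorem}
    \label{theorem:Permanent}
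    Fix $\lambda>1$, $R>0$, and $\Omega$. There is a fully polynomial randomised approximation scheme for each of the following.
    \begin{enumerate}
        \item The permanent of any $A\in\C^{n\times n}$ such that $\per(A_x)\neq0$ for all $x\in\D_\lambda^n$.
        \item The permanent of $I+B$ for any $B\in\C^{n\times n}$ such that $\norm{B}\leq R$ and $\per(I+zB)\neq0$ for all $z\in\Omega$.
    \end{enumerate}
    In the second case, the condition on zeros may be omitted if $R\leq2^{-23}$.
\end{theorem}

\begin{proof}
    For any $B\in\C^{n\times n}$, write $Y\coloneqq\diag(x)$ and
    \begin{equation}
        Z(x) \coloneqq \per(I+YB) = \sum_{S\subseteq[n]}\per(B[S])x^S, \qquad f(x) \coloneqq \det(I-YB)^{-1}. \notag
    \end{equation}
    Then $\log f=\sum_t\tr((YB)^t)/t$, whose multi-affine part is the generating polynomial of the directed cycles weighted by $B$. Hence $\MAP(f)$ is the generating polynomial of the sets of disjoint cycles, which is $Z$. This is the multi-affine case of MacMahon's master theorem. The components $f_t(x)$ can be computed in polynomial time from the traces.

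    In the first case, taking $x=0$ shows that the diagonal entries of $A$ are non-zero. Dividing each row by its diagonal entry, we may assume that $A=I+B$ and that $B$ has zero diagonal. Then $Z(x)=\per(A_x)$, and Theorem~\ref{theorem:Main} applies.

    In the second case, $\partial_jU_t$ is the multi-affine part of $(B(YB)^{t-1})_{jj}$ evaluated at $x_j=0$. This matrix entry has modulus at most $R^t$ when $\norm{x}_\infty\leq1$, so $Z$ is $4R$-bounded by Eq.~\eqref{equation:MAPBound}. By Corollary~\ref{corollary:Converse}, $Z$ has no zeros in $\D_\rho^n$ for $\rho=2^{-22}/R$, and Theorem~\ref{theorem:Main} applies. If $R\leq2^{-23}$, then $\rho\geq2$ and we may take $\Omega=\D_2$.
\end{proof}

A strictly diagonally-dominant matrix has non-zero permanent~\cite{barvinok2019}. The first class therefore contains all of the $\lambda$-permutationally-dominant matrices of Ref.~\cite{mann}, after permuting columns. It also contains matrices such as the Hadamard example, whose absolute row sums are of order $\sqrt{n}$.

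For the next application we use two results of Barvinok. First, the permanent of a complex matrix, and the hafnian of a complex symmetric matrix of even order, are non-zero if all entries satisfy $\abs{a_{ij}-1}\leq\frac{1}{2}$~\cite{barvinok2017}. Second, let $\mathcal{D}(A_1,\dots,A_n)\coloneqq[y_1\cdots y_n]\det(\sum_jy_jA_j)$ be the mixed discriminant of $n\times n$ matrices. There is an absolute constant $\delta_0>0$ such that $\mathcal{D}(I+z_1Q_1,\dots,I+z_nQ_n)\neq0$ whenever the $Q_j$ are real symmetric, $\norm{Q_j}\leq\delta_0$, and $\abs{z_j}\leq1$~\cite{barvinok2020}.

\begin{corollary}
    \label{corollary:Barvinok}
    Fix $0<\delta<\frac{1}{2}$ and $0<\delta'<\delta_0$. There is a fully polynomial randomised approximation scheme for the permanent and the hafnian of complex matrices with $\abs{a_{ij}-1}\leq\delta$. There is also one for $\mathcal{D}(I+z_1Q_1,\dots,I+z_nQ_n)$, where the $Q_j$ are real symmetric, $\norm{Q_j}\leq\delta'$, and $\abs{z_j}\leq1$.
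\end{corollary}

\begin{proof}
    Put $b_{ij}\coloneqq a_{ij}-1$, and let $e_t(Q)$ be the sum of the principal minors of $Q$ of order $t$. Expanding according to which $t$ factors contribute their non-constant term, and counting the completions, gives
    \begin{align}
        \per\big((1+x_iy_jb_{ij})_{i,j\in[n]}\big) &= \MAP\Bigg(\sum_{t=0}^n\frac{(n-t)!}{t!}\Big(\sum_{i,j}b_{ij}x_iy_j\Big)^t\Bigg), \notag \\
        \haf\big((1+x_ix_jb_{ij})_{i,j\in[2n]}\big) &= \MAP\Bigg(\sum_{t=0}^n\frac{(2n-2t-1)!!}{t!}\Big(\sum_{i<j}b_{ij}x_ix_j\Big)^t\Bigg), \notag \\
        \mathcal{D}(I+x_1z_1Q_1,\dots,I+x_nz_nQ_n) &= \MAP\Bigg(\sum_{t=0}^n(n-t)!\,e_t\Big(\sum_jx_jz_jQ_j\Big)\Bigg). \notag
    \end{align}
    After division by the constant terms, these identities provide efficiently computable lifts. The first two polynomials have no zeros in the polydisc of radius $(2\delta)^{-1/2}>1$, and the third has none in the polydisc of radius $\delta_0/\delta'>1$. Theorem~\ref{theorem:Main} applies to each.
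\end{proof}

Our last application uses a Gaussian representation directly. It covers the full range of norms in which Barvinok approximated sums of powers of principal minors in quasi-polynomial time~\cite{barvinok2020}.

\begin{theorem}
    \label{theorem:Minors}
    Fix $\lambda>1$ and an integer $r\geq2$. There is a fully polynomial randomised approximation scheme for $\sum_{S\subseteq[n]}\prod_{a=1}^r\det(B_a[S])$, where $B_1,\dots,B_r\in\C^{n\times n}$ satisfy $\norm{B_a}\leq1/\lambda$.
\end{theorem}

\begin{proof}
    Let $p(z)\coloneqq\sum_Sz^{r\abs{S}}\prod_a\det(B_a[S])$. If $\sum_Sa_Sx^S$ and $\sum_Sb_Sx^S$ have no zeros in $\D_1^n$, then neither does $\sum_Sa_Sb_Sx^S$~\cite{hinkkanen}. As in Ref.~\cite{barvinok2020}, applying this to the polynomials $\det(I+\lambda\diag(x)B_a)$ shows that $p$ has no zeros in $\D_\lambda$.

    Take $d=2r$. For $h=(h^{(1)},\dots,h^{(r)})\in\C^{2r}$, with indices modulo $r$, define
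    \begin{equation}
        \zeta_a(h) \coloneqq \exp\Big(2\pi i\big(u(h^{(a)})-u(h^{(a+1)})\big)\Big). \notag
    \end{equation}
    For standard Gaussian $h$ and $C\subseteq[r]$, the mean of $\prod_{a\in C}\zeta_a(h)$ is $1$ if $C$ is $\varnothing$ or $[r]$, and is $0$ otherwise. Let $Y_a(g)\coloneqq\diag(\zeta_a(g_1),\dots,\zeta_a(g_n))$. Expanding each determinant in principal minors gives $p(z)=\E[\prod_a\det(I+zY_a(g)B_a)]$. Hence (G1) holds with the non-random functions
    \begin{equation}
        F_t(g) \coloneqq \frac{(-1)^{t-1}}{t}\sum_{a=1}^r\tr\big((Y_a(g)B_a)^t\big). \notag
    \end{equation}
    For real $g$, we have $\abs{F_t(g)}\leq rn$. By Eq.~\eqref{equation:Lipschitz}, $\abs{\zeta_a(h+y)}\leq\exp(\pi e^{1/2}/4)<4$ for real $h$ and $\norm{y}_2\leq\frac{1}{16}$. Cauchy's estimate then gives $\norm{\nabla\zeta_a(h+y)}_2\leq128$ for $\norm{y}_2\leq\frac{1}{32}$. By the chain rule, $\norm{\nabla F_t(g+y)}_*\leq128r\cdot4^{t-1}$, so (G2) holds with $L=128r$. Matrix arithmetic over truncated power series gives (G3), and Lemma~\ref{lemma:Interpolation} applies.
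\end{proof}

\section{Lower Bounds}
\label{section:LowerBounds}

In this section we show that Theorem~\ref{theorem:Main} needs both its randomness and its multivariate hypothesis. The first bound is unconditional. Its use of the disjointness matrix parallels rank lower bounds for exact multilinear coefficient extraction (see Ref.~\cite{pratt}).

\begin{theorem}
    \label{theorem:Deterministic}
    Let $\lambda>1$, let $1\leq r\leq n/2$, and let $\epsilon=(4\lambda)^{-2r}/10$. Consider a deterministic algorithm that approximates $Z(\one)$ to relative error $\epsilon$, given an oracle for any lift of any $Z$ with no zeros in $\D_\lambda^n$. On some input, it makes more than $\frac{1}{2}\binom{n}{r}$ oracle calls.
\end{theorem}

\begin{proof}
    Let $N\coloneqq\binom{n}{r}$, and let $v(x)\coloneqq(x^S)_{\abs{S}=r}\in\C^N$. Suppose that the algorithm makes at most $N/2$ calls on the lift $f=1$. Let $\Pi$ be the orthogonal projection whose kernel is spanned by the vectors $v(x)$ at the queried points, so that $\tr(\Pi)\geq N/2$.

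    Let $W$ be the $N\times N$ matrix whose $(S,S')$ entry is $1$ if $S\cap S'=\varnothing$, and $0$ otherwise. It is the adjacency matrix of the Kneser graph, whose eigenvalues are the non-zero integers $(-1)^i\binom{n-r-i}{r-i}$ for $0\leq i\leq r$~\cite{godsilroyle}. Hence $\norm{W^{-1}}\leq1$. The polynomial
    \begin{equation}
        P(x) \coloneqq \frac{1}{N}v(x)^{\mathsf{T}}W^{-1}\Pi\,v(x) \notag
    \end{equation}
    is homogeneous of degree $2r$, vanishes at every queried point, and has modulus at most $1$ when $\norm{x}_\infty\leq1$. A product $x^Sx^{S'}$ is multi-affine exactly when $S$ and $S'$ are disjoint, and so
    \begin{equation}
        \MAP(P)(\one) = \frac{1}{N}\tr\big(WW^{-1}\Pi\big) \in \big[\tfrac{1}{2},1\big]. \notag
    \end{equation}
    By Eq.~\eqref{equation:MAPBound}, the polynomial $Z'\coloneqq1+10\epsilon\MAP(P)$ has no zeros in $\D_\lambda^n$. The algorithm returns the same number on the lifts $1$ and $1+10\epsilon P$. Since $1+5\epsilon\leq Z'(\one)\leq2$, this number cannot approximate both $1$ and $Z'(\one)$ to relative error $\epsilon$.
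\end{proof}

Taking $r=\lceil\log n\rceil$ gives a lower bound of $n^{\Omega(\log n)}$ calls at error $n^{-O(1)}$. This matches Barvinok's algorithm, because a coefficient of $Z$ of degree $t$ can be recovered from $2^t$ calls by inclusion--exclusion.

The second bound concerns the permanent itself. Counting the matchings with $k$ edges in a bipartite graph is \#W[1]-hard~\cite{curticapeanmarx}, so the conclusion of the following theorem is not expected to hold.

\begin{theorem}
    \label{theorem:Univariate}
    Fix $\lambda>1$. Suppose that there is a fully polynomial randomised approximation scheme for $\per(I+B)$ for all complex matrices $B$ such that $\per(I+zB)\neq0$ for all $z\in\D_\lambda$. Then the matchings with $k$ edges in a bipartite graph on $n$ vertices can be counted exactly in randomised time $2^{O(k)}\poly(n)$.
\end{theorem}

\begin{proof}
    For a weighted bipartite graph $G$, let $m_j(G)$ be the total weight of its matchings with $j$ edges. Let $\omega\coloneqq e^{2\pi i/k}$, so that
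    \begin{equation}
        \label{equation:RootsOfUnity}
        \prod_{j=1}^k(1+\alpha\omega^jy) = 1-(-\alpha y)^k.
    \end{equation}
    Given the input graph $G$, form $G'$ by adding $k$ isolated edges with weights $\beta\omega,\dots,\beta\omega^k$. By Eq.~\eqref{equation:RootsOfUnity}, $m_k(G')=m_k(G)-(-\beta)^k$.

    Orient the edges of $G'$ from left to right and add $k$ new vertices. Give the $j$th new vertex an arc of weight $\alpha\omega^j$ to every left vertex, and an arc of weight $1$ from every right vertex. Let $B$ be the weighted adjacency matrix of this digraph. A set of disjoint cycles consists of $j$ new vertices, a matching of $G'$ with $j$ edges, and two bijections between them, for some $j\leq k$. By Eq.~\eqref{equation:RootsOfUnity}, the terms with $0<j<k$ cancel, and
    \begin{equation}
        \per(I+zB) = 1-(-\alpha)^k(k!)^2m_k(G')z^{3k}. \notag
    \end{equation}
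    Hence, for any real $s$ and $\mu$, we can choose $\alpha$ and $\beta$ so that $\per(I+zB)=1+s(m_k(G)-\mu)z^{3k}$.

    Suppose that we know $\mu$ and $E$ with $\abs{m_k(G)-\mu}\leq E$, and take $s=\lambda^{-3k}/(2E)$. Then $\abs{\per(I+zB)-1}\leq\frac{1}{2}$ on $\D_\lambda$, so the assumed scheme applies. An approximation of $\per(I+B)$ to relative error $\lambda^{-3k}/8$ determines $m_k(G)$ to within $E/2$. Starting from $\mu=0$ and $E=n^{2k}$, after $O(k\log n)$ rounds we have $E<\frac{1}{2}$, which determines $m_k(G)$. Taking the median of the real parts of polynomially many runs in each round makes the total failure probability at most $\frac{1}{3}$.
\end{proof}

\section{Conclusion \& Outlook}
\label{section:ConclusionOutlook}

For multi-affine polynomials with an efficiently computable lift, a zero-free polydisc is enough for approximation in randomised polynomial time. The absolute convergence used in earlier sampling algorithms can be replaced by a condition that allows cancellation, and that is also necessary for zero-freeness. This gives polynomial-time algorithms for permanents, hafnians, and mixed discriminants of dense complex matrices, and the same estimator handles sums of powers of principal minors.

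Several questions remain. Our exponents are large and depend on the zero-free region, so the algorithm of Ref.~\cite{mann} remains much faster for diagonally-dominant matrices. Theorem~\ref{theorem:Deterministic} excludes only a derandomisation that treats the lift as a black box. We do not know whether Theorems~\ref{theorem:Permanent} and~\ref{theorem:Minors} have deterministic counterparts. Finally, Lemma~\ref{lemma:Interpolation} requires only a Gaussian representation, and it would be useful to construct such representations for quantum systems whose interactions are controlled by a spectral norm.

\end{document}
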